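# The critical value of a combinatorial testing problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Gaussian vector is either standard or has its mean raised by $\mu$ on an unknown member of a given class of sets. We give a combinatorial formula that locates the critical value of $\mu$, for every class, up to a universal additive constant and also up to a universal factor. It therefore gives the order of magnitude in all cases, and the exact leading constant whenever the critical value tends to infinity. The formula is an expectation threshold in the spirit of Kahn and Kalai, and it extends the Ingster–Donoho–Jin boundary from unstructured sets to arbitrary classes. It describes the whole risk curve under any prior, and it shows that the minimax risk always drops from near 1 to near 0 in a window of bounded width. We evaluate it for matroids and for planted sparse graphs.

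## 1. Introduction

Let $\mathcal C$ be a class of nonempty subsets of $[n]=\{1,\dots,n\}$, not necessarily of equal size. We observe $X=(X_1,\dots,X_n)$, whose components are independent normal variables of variance 1. Under the null hypothesis $\mathbb P_0$ all means vanish. Under the alternative $\mathbb P_{S,\mu}$, where $S\in\mathcal C$ is unknown, the mean is $\mu>0$ on $S$ and 0 elsewhere. The model is due to Arias-Castro, Candès, Helgason and Zeitouni (2008). Addario-Berry, Broutin, Devroye and Lugosi (2010) asked how the structure of $\mathcal C$ determines the smallest detectable $\mu$.

A test is a measurable function $f:\mathbb R^n\to[0,1]$. For a nonempty compact convex set $\Pi$ of priors on $\mathcal C$, the optimal risk is

$$
R_\Pi(\mu)=\inf_f\Big\{\mathbb E_0f+\max_{\pi\in\Pi}\sum_{S\in\mathcal C}\pi(S)\,\mathbb E_{S,\mu}(1-f)\Big\}.
$$

The uniform prior alone gives the Bayes risk $R^*$ of Addario-Berry et al. The set of all priors gives the minimax risk $\overline R{}^*$. The two agree when a group of permutations of $[n]$ acts transitively on $\mathcal C$, since the likelihood ratio test is then invariant. We call $\mu^*=\inf\{\mu:\overline R{}^*(\mu)\le 1/2\}$ the *critical value*.

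Addario-Berry et al. bounded the risk from above by the maximum and averaging tests, and from below by a second moment involving the overlap of two random members of $\mathcal C$. The order of $\mu^*$ is now understood in general. Abdalla, Paouris and Vershynin (2026) matched the overlap bound under regularity conditions. Zheng and Wang (2026) proved that, with the best prior, it is always correct up to a universal factor. That method cannot find the constant: for many disjoint sets it is already off by $\sqrt2$.

Exact constants have been obtained one class at a time. Examples are the class of all $K$-sets [Ingster (1997), Donoho and Jin (2004)], paths in a tree [Arias-Castro et al. (2008)], submatrices [Butucea and Ingster (2013), Goswami and Mukherjee (2026)] and unions of blocks [Kou and Walther (2022)]. Each case has its own test and its own lower bound argument. Choi, Patil and Rinaldo (2026) treat many classes of graphs, with thresholds resolved up to subpolynomial factors.

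Here we define a number $\mu_0$ from the sets in $\mathcal C$ alone and prove that

$$
|\mu^*-\mu_0|\le C\qquad\text{and}\qquad \mu_0/C\le\mu^*\le C\mu_0
$$

for every class, where $C$ is universal. The additive estimate is the main result. The multiplicative one has the same precision as that of Zheng and Wang, and comes out of the same proof at little extra cost.

The definition of $\mu_0$ uses spread measures, which arose in the study of the conjecture of Kahn and Kalai (2007); see Talagrand (2010) and Frankston, Kahn, Narayanan and Park (2021). Expectation thresholds have been applied to the recovery of subgraphs planted in Erdős–Rényi graphs by Mossel, Niles-Weed, Sohn, Sun and Zadik (2023) and by Lee, Pernice, Rajaraman and Zadik (2025). For detection in that model, see Elimelech and Huleihel (2025).

### Plan of the paper

Section 2 states the formula. Section 3 constructs a test that attains it, and Section 4 proves that no test does better. Section 5 contains examples. Throughout, $C$ denotes a universal constant whose value may change, and $\phi$ is the standard normal density.

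## 2. The formula

A *code* is a function $q\ge0$ on the nonempty subsets of $[n]$ with $\sum_Aq(A)\le1$. A random vector $w\in[0,\infty)^n$ is *spread* if

$$
\mathbb E\prod_{i\in J}w_i\le1\qquad\text{for all }J\subset[n].
$$

For instance, $w=\kappa\mathbf 1_A$ is spread exactly when the random set $A$ is $\kappa$-spread in the usual sense, that is, when $\mathbb P\{J\subset A\}\le\kappa^{-|J|}$ for all $J$. Given $w$, we write $h_i=\log\max(1,w_i)$ and $h(B)=\sum_{i\in B}h_i$. If $w$ is spread, then for every fixed $B$,

$$
\mathbb E\,e^{h(B)}\le\mathbb E\prod_{i\in B}(1+w_i)\le2^{|B|}.\tag{2.1}
$$

For $\mu\ge1$ and $h\ge0$, let

$$
\psi_\mu(h)=\begin{cases}(\mu+\sqrt{2h})^2/2,&\text{if }h\le\mu^2/2,\\ \mu^2+2h,&\text{if }h>\mu^2/2.\end{cases}
$$

For $\mu<1$, let $\psi_\mu(h)=\psi_1(h)+2\log\mu$. This function increases in both $\mu$ and $h$.

**Definition.** A set $S$ is *$(\mu,q)$-exposed* if there is a spread vector $w$ such that, almost surely, some nonempty $A\subset S$ satisfies

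$$
\sum_{i\in A}\psi_\mu(h_i)\ge\log\frac1{q(A)}.\tag{2.2}
$$

Put

$$
r_\Pi(\mu)=\inf_q\,\max_{\pi\in\Pi}\,\pi\{S:\ S\text{ is not }(\mu,q)\text{-exposed}\},
$$

$$
\mu_0=\inf\{\mu:\ \text{for some code }q,\text{ every }S\in\mathcal C\text{ is }(\mu,q)\text{-exposed}\}.
$$

To interpret (2.2), think of $A$ as a witness and of $\log(1/q(A))$ as the price of searching for it. With $w=0$ and $\mu\ge1$, the condition reads $|A|\mu^2/2\ge\log(1/q(A))$, as for a scan test. If $S$ contains a $\kappa$-spread family of witnesses, we may expect one of them to carry noise of about $z=\sqrt{2\log\kappa}$ on each element. Each element then supplies evidence $(\mu+z)^2/2$. Once $z>\mu$, it is better to count witnesses than to look for the best one, and this gives the second branch of $\psi_\mu$.

**Theorem 2.1.** *Let $\mu>0$ and $0<\varepsilon\le1/2$, and set*

$$
\mu^+=\begin{cases}\mu+20\sqrt{\log(2/\varepsilon)},&\text{if }\mu\ge1,\\ (8/\varepsilon)^4\mu,&\text{if }\mu<1.\end{cases}
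$$

*Then, for every class $\mathcal C$ and every $\Pi$,*

$$
R_\Pi(\mu^+)\le r_\Pi(\mu)+\varepsilon\qquad\text{and}\qquad r_\Pi(\mu^+)\le R_\Pi(\mu)+\varepsilon .
$$

The two inequalities follow from Propositions 3.1 and 4.1, respectively.

**Corollary 2.1.** *For $0<\varepsilon\le1/2$ there is a constant $C_\varepsilon$ such that, for every class,*

$$
\overline R{}^*(\mu)\le\varepsilon\quad\text{if }\mu>\min(\mu_0+C_\varepsilon,\,C_\varepsilon\mu_0),
$$

$$
\overline R{}^*(\mu)\ge1-\varepsilon\quad\text{if }\mu<\max(\mu_0-C_\varepsilon,\,\mu_0/C_\varepsilon).
$$

*In particular, $|\mu^*-\mu_0|\le C$ and $\mu_0/C\le\mu^*\le C\mu_0$. Along any sequence of classes with $\mu^*\to\infty$, we have $\mu^*/\mu_0\to1$.*

*Proof.* When $\Pi$ contains all priors, $r_\Pi$ equals 1 below $\mu_0$ and 0 above it. Also, $\mu^+\le\min(\mu+C_\varepsilon,C_\varepsilon\mu)$, and $\overline R{}^*$ is nonincreasing in $\mu$. Now apply the theorem. ∎

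**Remark (Precision and scope).** The order of the shift $\sqrt{\log(2/\varepsilon)}$ is optimal. For the class of singletons, $\overline R{}^*(\sqrt{2\log n}+t)$ converges to the normal tail probability at $t$; see Ingster and Suslina (2003). When $\mu^*$ stays bounded, the theorem gives only its order of magnitude. We make no claim about efficient computation.

We need three properties of $\psi_\mu$.

**Lemma 2.1.** *Let $h,c\ge0$.*

(i) *If $\mu\ge1$, then $\psi_\mu(h)=\max_{0\le z\le\sqrt{2h}}\{(\mu+z)^2/2+2h-z^2\}$, and the maximum is attained at $z=\min(\mu,\sqrt{2h})$.*

(ii) *If $\mu\ge1$, then $\psi_{\mu+6\sqrt c}((h-c)_+)\ge\psi_\mu(h)+6c$.*

(iii) *For all $\mu>0$, $\psi_\mu(h)\ge2h+2\log\mu$. If $\mu\le1$, then also $\psi_\mu(h)\le2h+2\log\mu+1$.*

*Proof.* The derivative in $z$ of the expression in (i) is $\mu-z$, which proves (i).

For (ii), let $z$ be the maximizer in (i), and put $z'=(z-\sqrt{2c})_+$ and $h'=(h-c)_+$. Then

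$$
z'^2\le2h',\qquad 2h'-z'^2\ge2h-z^2-2c,\qquad \mu+6\sqrt c+z'\ge\mu+z+4\sqrt c .
$$

Using $z'$ in (i) therefore gives at least $\psi_\mu(h)+8c-2c$.

For (iii) with $\mu\ge1$, take $z=0$ and use $\mu^2/2\ge2\log\mu$. For $\mu\le1$, note that $1/2\le\psi_1(h)-2h\le1$. ∎

## 3. A test based on witnesses

The test is built in two steps. We first find a statistic that is large with a probability exponentially small in the size of the witness. We then smooth it to obtain a reliable test.

### Amplification

Let $Z$ be a standard normal vector and let $U_\tau F(x)=\mathbb EF(\tau x+\sqrt{1-\tau^2}Z)$. The reverse hypercontractive inequality of Borell (1982) states that, for $F\ge0$, $r\le p<1$ and $\tau^2\le(1-p)/(1-r)$,

$$
\|U_\tau F\|_r\ge\|F\|_p ,
$$

where the norms are taken under the standard Gaussian measure. Reverse inequalities of this kind are also used for testing by Zheng and Wang (2026), who credit a related boosting argument to Nagda and Wein.

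**Lemma 3.1.** *Let $G\ge0$ satisfy $\mathbb E_0G\le1$. Let $0<b\le1/2$, $\lambda>0$, $M\ge1$ and $\mu'\ge(1+2b)\lambda$. There is a test with type I error at most $M^{-1/2}$ whose type II error under $\mathbb P_{S,\mu'}$ is at most $M^{-1/2}$ for every $S$ with $\mathbb E_{S,\lambda}G^b\ge M$.*

*Proof.* Put $\tau=\lambda/\mu'$, so that $\tau^2\le(1+2b)^{-2}\le(1-b)/(1+b)$. Reject when $U_\tau G(X)\ge\sqrt M$. Since $\mathbb E_0U_\tau G\le1$, Markov's inequality bounds the type I error.

Apply Borell's inequality to $F=G(\lambda\mathbf 1_S+\cdot)$ with $p=b$ and $r=-b$. This gives $\mathbb E_{S,\mu'}(U_\tau G)^{-b}\le1/M$. The type II error is thus at most $M^{b/2-1}\le M^{-1/2}$. ∎

### The statistic

Given a code $q$ and an odd function $g$ with $\mathbb E_0g(X_1)^2\le1$, let

$$
T_k=\sum_{|A|=k}\sqrt{q(A)}\prod_{i\in A}g(X_i),\qquad G=\sum_{k\ge1}T_k^2 .
$$

Products over distinct sets are orthogonal under $\mathbb P_0$, so $\mathbb E_0G\le1$.

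**Proposition 3.1.** *For every code $q$ there is a test with type I error at most $\varepsilon/2$ whose type II error under $\mathbb P_{S,\mu^+}$ is at most $\varepsilon/2$ for every $(\mu,q)$-exposed $S$.*

*Proof.* We apply Lemma 3.1 with $M=4/\varepsilon^2$. Fix an exposed set $S$ and a corresponding spread vector $w$, independent of $X$. Let $A=A(w)$ be the first subset of $S$, in some fixed order, that satisfies (2.2). Thus

$$
1\le\sqrt{q(A)}\prod_{i\in A}e^{\psi_\mu(h_i)/2}.\tag{3.1}
$$

Choose $k\ge1$ with $\mathbb P\{|A|=k\}\ge2^{-k}$. We write $\mathbb E_w$ for expectation over $w$ alone.

*Weak signals.* Suppose that $\mu<1$. Take $g(x)=x$, $b=1/2$ and $\lambda=7M\mu$, so that $2\lambda\le\mu^+$. Average (3.1) over the event $\{|A|=k\}$. By Lemma 2.1(iii) and (2.1),

$$
2^{-k}\le(2\sqrt e\,\mu)^k\sum_{B\subset S,\,|B|=k}\sqrt{q(B)} .
$$

Since $4\sqrt e<7$, we get $\mathbb E_{S,\lambda}G^{1/2}\ge\mathbb E_{S,\lambda}T_k\ge(\lambda/(7\mu))^k\ge M$, as required.

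*Strong signals.* Suppose that $\mu\ge1$. Take

$$
g(x)=\operatorname{sgn}(x)\,e^{x^2/4-|x|/2},\qquad s=\sqrt{104+16\log(2/\varepsilon)},\qquad \lambda=\mu+s,\qquad b=\frac{s}{2\lambda}.
$$

Then $\mathbb E_0g(X_1)^2=2/\sqrt{2\pi}<1$ and $(1+2b)\lambda=\mu+2s\le\mu^+$. From now on $X$ has law $\mathbb P_{S,\lambda}$.

We first separate a positive part of the signal from a symmetric remainder, using the identity

$$
\phi(x-\lambda)=\phi(|x|+\lambda)+\mathbf 1_{\{x>0\}}\,\phi(x-\lambda)\,(1-e^{-2\lambda x}).
$$

Given $X$, put each $i\in S$ with $X_i>0$ into a set $U$ with probability $1-e^{-2\lambda X_i}$, independently. Let $\mathcal F$ be generated by $U$ and all the $|X_i|$. Given $\mathcal F$, the signs of the $X_i$ with $i\notin U$ are independent and fair. Hence, with $Y_i=g(X_i)\mathbf 1_{\{i\in U\}}\ge0$,

$$
V:=\mathbb E[T_k\mid\mathcal F]=\sum_{|B|=k}\sqrt{q(B)}\prod_{i\in B}Y_i .
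$$

A polynomial $T$ of degree at most $k$ in fair signs satisfies $\mathbb ET^4\le9^k(\mathbb ET^2)^2$ [Bonami (1970)]. The Paley–Zygmund inequality for $T_k^2$ therefore gives

$$
\mathbb P\{|T_k|\ge V/2\mid\mathcal F\}\ge\tfrac9{16}\,9^{-k}\ge16^{-k}.\tag{3.2}
$$

Next we show that $V$ is large with fair probability. This is a second moment argument for spread measures, as in Mossel, Niles-Weed, Sun and Zadik (2022). For $i\in S$ and $z\ge0$, let

$$
E_i(z)=\{i\in U,\ X_i\ge\lambda+z-1\}.
$$

Its probability $p(z)$ is at least half the normal tail at $z-1$. That tail is at least $\phi(z)$, so $p(z)\ge e^{-z^2/2}/6$. Set $z_i=\min(\mu,\sqrt{2h_i})$ and

$$
\Xi=\mathbb E_w\Big[\mathbf 1_{\{|A|=k\}}\prod_{i\in A}\frac{\mathbf 1_{E_i(z_i)}}{p(z_i)}\Big].
$$

Then $\mathbb E\Xi\ge2^{-k}$. Let primes refer to an independent copy of $w$. The events $E_i(z)$ are independent over $i$ and nested in $z$, so by (2.1),

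$$
\mathbb E\Xi^2\le\mathbb E\Big[\mathbf 1_{\{|A|=k\}}\prod_{i\in A\cap A'}\frac1{p(\min(z_i,z_i'))}\Big]\le6^k\,\mathbb E\big[\mathbf 1_{\{|A|=k\}}e^{h'(A)}\big]\le12^k .
$$

By Paley–Zygmund again,

$$
\mathbb P\{\Xi\ge4^{-k}\}\ge\tfrac14\,48^{-k}\ge192^{-k}.\tag{3.3}
$$

It remains to compare $\Xi$ with $V$. For $x\ge1$, $\log g(x)=((x-1)^2-1)/4$ is increasing. As $s\ge8$, on $E_i(z_i)$ we have

$$
\log Y_i\ge\frac{(\mu+z_i+s-2)^2-1}{4}\ge\frac{(\mu+z_i)^2}{4}+\frac{s\lambda}8 .
$$

Lemma 2.1(i) gives $\psi_\mu(h_i)/2=(\mu+z_i)^2/4+h_i-z_i^2/2$. Consequently,

$$
e^{\psi_\mu(h_i)/2}\,\frac{\mathbf 1_{E_i(z_i)}}{p(z_i)}\le6\,e^{-s\lambda/8}e^{h_i}Y_i .
$$

Multiply the integrand of $\Xi$ by the right-hand side of (3.1), sum over the possible values of $A$, and use (2.1). This yields

$$
\Xi\le(12e^{-s\lambda/8})^kV .
$$

Together with (3.2) and (3.3), it shows that $|T_k|\ge(e^{s\lambda/8}/96)^k$ with probability at least $3072^{-k}$. Since $2b\le1$, $2b\lambda=s$ and $96\cdot3072<e^{13}$,

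$$
\mathbb E_{S,\lambda}G^b\ge3072^{-k}\big(e^{s\lambda/8}/96\big)^{2bk}\ge e^{k(s^2/8-13)}=M^k\ge M .\qquad∎
$$

## 4. The lower bound

The lower bound uses the truncated second moment method, as in Ingster (1997) and Butucea and Ingster (2013). Instead of designing a truncation for a given class, we choose it by a concave optimization. The optimality condition produces a code, and it shows that the sets that have to be truncated are exposed.

The following lemma turns the entropy of a random set into spread weights.

**Lemma 4.1.** *Let $A$ be a random $k$-set with law $\nu$. There is a spread vector $u$, defined jointly with $A$, such that $\prod_{i\in A}u_i\ge e^{-k}/\nu(A)$ almost surely.*

*Proof.* List $A$ in uniformly random order as $i_1,\dots,i_k$. Let $p_j$ be the conditional probability of the realized $i_j$ given $i_1,\dots,i_{j-1}$. Put $u_{i_j}=1/(kp_j)$, and $u_i=0$ for $i\notin A$. Since $\prod_jp_j=\nu(A)/k!$,

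$$
\prod_{i\in A}u_i=\frac{k!}{k^k\nu(A)}\ge\frac{e^{-k}}{\nu(A)} .
$$

Now fix $J$. There are at most $k^{|J|}$ ways to assign positions in the list to the elements of $J$. Fix one, and let $I$ be the set of positions used. Its contribution to $\mathbb E\prod_{i\in J}u_i$ is

$$
k^{-|J|}\sum\prod_{j\notin I}p_j ,
$$

where the sum is over lists of positive probability with the prescribed entries. Summing over the free entries from last to first bounds the sum by 1. Hence $u$ is spread. ∎

**Proposition 4.1.** *There is a code $q$ such that, for every $\pi\in\Pi$,*

$$
\pi\{S:\ S\text{ is not }(\mu^+,q)\text{-exposed}\}\le R_\Pi(\mu)+\varepsilon .
$$

*Proof.* Put $\eta=\varepsilon/3$.

*Marks.* We attach to a contaminated observation $\mu+Z$, with $Z$ standard normal, a mark $y\in\{0,1,2,\dots\}$ and a weight $\gamma(y)$:

- if $\mu\ge1$, let $y=\max(0,\lfloor Z-1\rfloor)$ and $\gamma(y)=2e^{(\mu+2+y)^2/4}$;
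- if $\mu<1$, let $y=0$ and $\gamma(0)=2\mu$.

Let $p$ be the law of the mark. Let $\ell_y$ be the density, relative to the standard normal law, of $\mu+Z$ given the mark $y$. Then $\mathbb E_0\ell_y=1$, and we claim that

$$
\mathbb E_0[\ell_y\ell_{y'}]\le1+\gamma(y)\gamma(y').\tag{4.1}
$$

For $\mu<1$, this says $e^{\mu^2}\le1+4\mu^2$. For $\mu\ge1$, the mark $y$ forces $Z<y+2$ and has probability at least $\phi(y+2)$. Thus

$$
\mathbb E_0\ell_y^2\le\sup\ell_y\le\frac{e^{\mu^2/2+\mu(y+2)}}{\phi(y+2)}\le\gamma(y)^2 ,
$$

and (4.1) follows by the Cauchy–Schwarz inequality. In both cases $\mathbb E\gamma(y)<\infty$ and

$$
\mathbb E\,e^{y^2/2}\le\mathbb E\,e^{(Z-1)_+^2/2}\le2 .\tag{4.2}
$$

*Truncations.* Consider pairs $(S,\mathbf y)$ with $S\in\mathcal C$ and $\mathbf y=(y_i)_{i\in S}$, and put $p(\mathbf y)=\prod_ip(y_i)$. A *truncation* is a nonnegative measure $\sigma$ on such pairs with $\sigma(S,\mathbf y)\le\pi(S)p(\mathbf y)$ for some $\pi\in\Pi$. Write $|\sigma|$ for its total mass, and define

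$$
L_\sigma=\sum_{S,\mathbf y}\sigma(S,\mathbf y)\prod_{i\in S}\ell_{y_i}(X_i),\qquad a_A=\sum_{S\supset A}\sum_{\mathbf y}\sigma(S,\mathbf y)\prod_{i\in A}\gamma(y_i)\quad(A\ne\emptyset).
$$

Then $\mathbb E_0L_\sigma=|\sigma|$. To bound $\mathbb E_0L_\sigma^2$, apply (4.1) to each $i\in S\cap S'$ and expand the product over subsets of $S\cap S'$. This gives $\operatorname{Var}_0L_\sigma\le\sum_Aa_A^2$.

Moreover, $L_\sigma$ is at most the likelihood ratio of the prior $\pi$. Hence

$$
R_\Pi(\mu)\ge\mathbb E_0\min(1,L_\sigma)\ge|\sigma|-\mathbb E_0\big|L_\sigma-|\sigma|\big|\ge|\sigma|-\Big(\sum_Aa_A^2\Big)^{1/2}.\tag{4.3}
$$

*The best truncation.* The truncations form a convex set that is compact under pointwise convergence. By dominated convergence, $|\sigma|$ and the $a_A$ are continuous on this set. Let $\sigma$ maximize

$$
|\sigma|-\frac1{2\eta^2}\sum_Aa_A^2 ,
$$

and, for this $\sigma$, set

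$$
W(S,\mathbf y)=\sum_{\emptyset\ne A\subset S}a_A\prod_{i\in A}\gamma(y_i).
$$

Differentiating along the segment from $\sigma$ to any truncation $\sigma'$ gives

$$
\int(1-W/\eta^2)\,d\sigma'\le|\sigma|-\eta^{-2}\sum_Aa_A^2 .\tag{4.4}
$$

The choice $\sigma'=0$ shows that $\sum_Aa_A^2\le\eta^2$. Therefore $q(A)=a_A^2$ is a code, and (4.3) gives $|\sigma|\le R_\Pi(\mu)+\eta$.

Let $\mathcal B$ be the class of those $S$ for which $p\{\mathbf y:W(S,\mathbf y)>\eta^3\}<\eta$. Given any $\pi\in\Pi$, take for $\sigma'$ the restriction of $\pi(S)p(\mathbf y)$ to $\{W\le\eta^3\}$. Then (4.4) yields $(1-\eta)^2\pi(\mathcal B)\le|\sigma|$, and so

$$
\pi(\mathcal B)\le R_\Pi(\mu)+3\eta=R_\Pi(\mu)+\varepsilon .
$$

It remains to prove that every $S\notin\mathcal B$ is $(\mu^+,q)$-exposed.

*Construction of the spread vector.* Fix $S\notin\mathcal B$. Draw $\mathbf y$ from $p$ conditioned on $W(S,\mathbf y)>\eta^3$, an event of probability at least $\eta$. Let $W_k$ be the part of $W(S,\mathbf y)$ coming from sets of size $k$. Choose $k=k(\mathbf y)\ge1$ with $W_k\ge2^{-k}\eta^3$.

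Given $\mathbf y$, draw a $k$-subset $A$ of $S$ with probability

$$
\nu(A)=\frac{a_A}{W_k}\prod_{i\in A}\gamma(y_i),
$$

and let $u$ be given by Lemma 4.1. Then

$$
\prod_{i\in A}\gamma(y_i)u_i\ge\frac{e^{-k}W_k}{a_A}\ge\frac{(\eta^3/(2e))^k}{\sqrt{q(A)}},
$$

which we rewrite as

$$
\log\frac1{q(A)}\le\sum_{i\in A}2\log\frac{2e\,\gamma(y_i)u_i}{\eta^3}.\tag{4.5}
$$

Define $w_i=(\eta/4)\,e^{y_i^2/2}(1+u_i)$ for $i\in S$, and $w_i=0$ otherwise. Given $\mathbf y$, the vector $u$ is spread. Before conditioning, the marks are independent and satisfy (4.2). Hence, for nonempty $J\subset S$,

$$
\mathbb E\prod_{i\in J}w_i\le\eta^{-1}(\eta/4)^{|J|}\,2^{|J|}\,2^{|J|}\le1 ,
$$

so $w$ is spread. For $i\in S$ we have $h_i=(\tilde h_i-c)_+$, where $c=\log(4/\eta)$ and $\tilde h_i=y_i^2/2+\log(1+u_i)$.

If $\mu\ge1$, then $\mu^+\ge\mu+2+6\sqrt c$. Lemma 2.1(ii), followed by Lemma 2.1(i) with $z=y_i$, gives

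$$
\psi_{\mu^+}(h_i)\ge\psi_{\mu+2}(\tilde h_i)+6c\ge\frac{(\mu+2+y_i)^2}2+2\log(1+u_i)+6c=2\log\frac{32\,\gamma(y_i)(1+u_i)}{\eta^3}.
$$

If $\mu<1$, then $\mu^+\ge25\gamma(0)/\eta^4$, and Lemma 2.1(iii) gives

$$
\psi_{\mu^+}(h_i)\ge2\log\frac{\mu^+\eta(1+u_i)}4\ge2\log\frac{6\,\gamma(0)(1+u_i)}{\eta^3}.
$$

In either case $\psi_{\mu^+}(h_i)$ is at least the $i$th summand of (4.5). Thus (2.2) holds at $\mu^+$, and $S$ is exposed. ∎

## 5. Examples

To bound $\mu_0$ from above, one exhibits a code and spread witnesses. The next lemma is convenient for bounding it from below. For a prior $\pi$, write $\pi[A]=\pi\{S:A\subset S\}$.

**Lemma 5.1.** *Let $\pi$ be a prior, and let $\rho_S$ be a code for each $S\in\mathcal C$. If $\mu>\mu_0$, there exist $S$ with $\pi(S)>0$, a nonempty $A\subset S$ and $h\in[0,\infty)^n$ such that*

$$
\sum_{i\in A}\big(\psi_\mu(h_i)-h_i\big)\ge\log\frac1{\pi[A]}-2|A|,\tag{5.1}
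$$

$$
h(B)\le\log\frac1{\rho_S(B)}+2|B|\qquad\text{for all nonempty }B\subset S.\tag{5.2}
$$

*Proof.* Let $q$ expose every set. Draw $S$ from $\pi$, and then draw its spread vector. By (2.1), each of the sums

$$
\sum_{B\subset S}\frac{q(B)}{\pi[B]}\,2^{-|B|}e^{h(B)},\qquad\sum_{B\subset S}\rho_S(B)\,2^{-|B|}e^{h(B)}
$$

over nonempty $B$ has expectation at most 1. With positive probability both are at most 2. The second sum then gives (5.2). The first, combined with (2.2), gives (5.1). ∎

For $a,h\ge0$, define

$$
\beta(a,h)=\begin{cases}\sqrt{2a}-\sqrt{2h},&\text{if }a\ge4h,\\ \sqrt{(a-2h)_+},&\text{if }a<4h.\end{cases}
$$

For $\mu\ge1$, we have $\psi_\mu(h)\ge a$ if and only if $\mu\ge\beta(a,h)$. The function $\psi_\mu(h)-h$ is increasing and concave in $h$. By Lemma 2.1(ii), for $\mu\ge1$ and $c\ge0$,

$$
\psi_\mu(h+c)-(h+c)\ge a-h-c\quad\Longrightarrow\quad\mu\ge\beta(a,h)-6\sqrt c .\tag{5.3}
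$$

The estimates in this section are additive, so we may assume throughout that $\mu\ge1$.

### 5.1. $K$-sets

Let $\mathcal C$ consist of all $K$-subsets of $[n]$. Take $q$ uniform on singletons, $A$ a uniformly random singleton in $S$, and $w=K\mathbf 1_A$. Then (2.2) reads $\psi_\mu(\log K)\ge\log n$.

Conversely, let $\pi$ be uniform, so that $\pi[A]\le(K/n)^{|A|}$, and let $\rho_S$ be uniform on the singletons in $S$. Lemma 5.1 gives an element with $h_i\le\log K+2$ and $\psi_\mu(h_i)-h_i\ge\log(n/K)-2$. By (5.3) and Corollary 2.1,

$$
|\mu^*-\beta(\log n,\log K)|\le C\qquad\text{for all }1\le K\le n .
$$

For $K$ a power of $n$, this is the boundary of Ingster (1997) and Donoho and Jin (2004).

### 5.2. Matroids and spanning trees

Let $\mathcal C$ be the class of bases of a matroid of rank $K\ge1$, and put $k(B)=\min_{S\in\mathcal C}|S\cap B|$. For the spanning trees of a connected graph, $k(B)+1$ is the number of components left after deleting the edges in $B$.

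**Proposition 5.1.** *For every matroid,*

$$
\Big|\mu^*-\min_{B:\,k(B)\ge1}\beta\big(\log|B|,\log k(B)\big)\Big|\le C\sqrt{1+\log\log(3K)} .
$$

*Proof.* For the upper bound, take $q$ uniform on the singletons in $B$, $A$ a uniformly random singleton in $S\cap B$, and $w=k(B)\mathbf 1_A$.

For the lower bound, let $x$ be the point of least Euclidean norm in the base polytope. Every point of that polytope is the vector of marginals of a prior with $\pi[A]\le\prod_{i\in A}x_i$ for all $A$ [Chekuri, Vondrák and Zenklusen (2010)]. Take such a prior for $x$.

Every base satisfies $\langle x,\mathbf 1_S\rangle\ge\|x\|^2$, with equality on average under $\pi$. So each $S$ in the support of $\pi$ has minimum $x$-weight. By the greedy algorithm, $|S\cap B_i|=k(B_i)$ for every level set $B_i=\{j:x_j\ge x_i\}$. Averaging over $S$ gives $x_i\le k(B_i)/|B_i|$.

Order $S$ by decreasing $x_i$, and give its $j$th singleton the weight $1/(j(1+\log K))$ in $\rho_S$. Lemma 5.1 yields an element $i\in S$ with

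$$
h_i\le\log k(B_i)+\log(1+\log K)+2,\qquad\psi_\mu(h_i)-h_i\ge\log\frac{|B_i|}{k(B_i)}-2 .
$$

Now use (5.3) and Corollary 2.1. ∎

### 5.3. Sparse graphs

Let $H$ be a graph with at most $m$ vertices, where $m\ge3$, and with maximum degree $\Delta\ge1$. Let $\mathcal C$ consist of the edge sets of the copies of $H$ in the complete graph $K_m$. Write $v(F)$ and $e(F)$ for the numbers of vertices and edges of a graph $F$, and $M(F)$ for the number of copies of $F$ in $H$.

**Proposition 5.2.** *With $D=1+\log\Delta+\log\log m$,*

$$
\Big|\mu^*-\min_F\frac{\beta\big(v(F)\log m,\ \log M(F)\big)}{\sqrt{e(F)}}\Big|\le C\sqrt D ,
$$

*where $F$ ranges over the connected subgraphs of $H$ with at least one edge.*

For every sequence of graphs with $\Delta=m^{o(1)}$, this determines $\mu^*$ up to $o(\sqrt{\log m})$.

*Proof.* For $F$ with $k$ edges, put $a_F=v(F)(\log m)/k$ and $h_F=(\log M(F))/k$. The quantity being minimized is $\beta(a_F,h_F)$. A connected graph with $k$ edges is traced by a closed walk of length $2k$ from any of its vertices. So at most $\Delta^{2k}$ such subgraphs of $H$ contain a given vertex.

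For the upper bound, let $q$ be uniform on the copies of $F$ in $K_m$, so that $\log(1/q(A))\le ka_F$ on these copies. Let $A$ be a uniformly random copy of $F$ in $S$, and put $\kappa=M(F)^{1/k}/\Delta^2$. For nonempty $J$ we have $\mathbb P\{J\subset A\}\le\kappa^{-k}$. Thus $w=\kappa\mathbf 1_A$ is spread if $\kappa\ge1$; otherwise take $w=0$. In both cases $h_i=(h_F-2\log\Delta)_+$ on $A$. By Lemma 2.1(ii),

$$
\mu_0\le\max\big(1,\beta(a_F,h_F)\big)+6\sqrt{2\log\Delta}.
$$

For the lower bound, let $t_k$ be the number of isomorphism types of connected $k$-edge subgraphs of $H$. Then $t_k\le\min\{(k+1)^{2k},m\Delta^{2k}\}$. Using the first bound for $k\le\log m$ and the second otherwise, we get $\log t_k\le CkD$. Put $\rho_S(B)=1/(2^kt_kM(B))$ for connected $B\subset S$ with $k$ edges, and let $\pi$ be uniform.

A connected $k$-edge graph $F\subset H$ has at most $(2\Delta)^k$ automorphisms, and hence at most $M(F)(2\Delta)^k$ embeddings in $H$. Also, $m(m-1)\cdots(m-v+1)\ge(m/e)^v$. Hence an edge set $A$ with components $F_1,\dots,F_l$ satisfies

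$$
\log\frac1{\pi[A]}\ge\sum_{j=1}^l e(F_j)\,\big(a_{F_j}-h_{F_j}-CD\big).
$$

By (5.1), the set $A$ of Lemma 5.1 has a component $F$ on which the average of $\psi_\mu(h_i)-h_i$ is at least $a_F-h_F-CD$. By (5.2), the average of $h_i$ on $F$ is at most $h_F+CD$. Jensen's inequality and (5.3) give $\mu\ge\beta(a_F,h_F)-C\sqrt D$ for every $\mu>\max(1,\mu_0)$. Corollary 2.1 completes the proof. ∎

**Example (A planted path).** Let $H$ be a path with $\lfloor m^\alpha\rfloor$ edges, where $0<\alpha<1$. Its connected subgraphs are paths. The path with $k$ edges has $k+1$ vertices and at most $m^\alpha$ copies, and it has $m^{\alpha+o(1)}$ copies when $k$ is fixed. Proposition 5.2 gives

$$
\lim_{m\to\infty}\frac{(\mu^*)^2}{2\log m}=\begin{cases}1-\alpha,&\text{if }\alpha\ge1/2,\\[2mm] 1-\alpha+\displaystyle\min_{k\ge1}\frac{\big(1-\sqrt{(k+1)\alpha}\big)^2}{k},&\text{if }\alpha<1/2.\end{cases}
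$$

For $\alpha<1/2$, the best witness is a subpath with about $1/\alpha$ vertices. The boundary has infinitely many phases, and it touches the line $1-\alpha$ exactly when $1/\alpha$ is an integer. In this range the overlap bound cannot certify a value above $1/2$, while the maximum test guarantees only the value 1. The true limit lies strictly between them.
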